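\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BF}{\mathbb F}
\newcommand{\BH}{\mathbb H}
\newcommand{\CT}{\mathcal T}
\newcommand{\CR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\ex}{ex}

\title[Rank and genus of non-Haken $3$-manifolds]{Rank and genus of non-Haken $3$-manifolds are asymptotically equal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a non-Haken $3$-manifold whose fundamental group has rank $k$ has Heegaard genus $k+o(k)$. More generally, a closed, orientable hyperbolic $3$-manifold with a finite cover of rank $k$ contains a Heegaard surface or an incompressible surface of genus at most $k+o(k)$. The error term depends only on $k$.
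\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, orientable $3$-manifold. Write $\rank(M)$ for the least number of generators of $\pi_1M$, and $\genus(M)$ for the least genus of a Heegaard splitting of $M$. A spine of either handlebody of a splitting carries $\pi_1M$, so
$$\rank(M)\le \genus(M).$$
Waldhausen \cite{Wa} asked whether equality always holds. Boileau--Zieschang \cite{BZ} found Seifert fibered counterexamples, Schultens--Weidmann \cite{SW} found graph manifolds for which the difference grows linearly with the rank, and Li \cite{Li} found hyperbolic manifolds for which it is arbitrarily large.

All these examples are assembled along incompressible surfaces. Call $M$ \emph{non-Haken} if it is closed, orientable and irreducible, and contains no two-sided incompressible surface. Such manifolds can have arbitrarily large genus \cite{Ag1}, and for them Waldhausen's question is open, see \cite[\S8]{Li}. We prove that it has a positive answer to first order.

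\begin{theorem}\label{nonhaken}
For every $\epsilon>0$ there is some $C=C(\epsilon)$ such that every non-Haken $3$-manifold $M$ satisfies
$$\rank(M)\ \le\ \genus(M)\ \le\ (1+\epsilon)\rank(M)+C.$$
In particular, $\genus(M)/\rank(M)\to1$ as $\genus(M)\to\infty$.
\end{theorem}

By geometrization, a non-Haken manifold is either hyperbolic or Seifert fibered of genus at most $2$. So Theorem \ref{nonhaken} follows from our main result, which applies to Haken manifolds as well.

\begin{theorem}\label{main}
For every $\epsilon>0$ there is some $C=C(\epsilon)$ as follows. Suppose that a closed, orientable hyperbolic $3$-manifold $M$ has a finite cover of rank $k$, and let $h=(1+\epsilon)k+C$. Then $M$ contains
\begin{enumerate}
\item a Heegaard surface of genus at most $h$, or
\item a separating incompressible surface of genus at most $h$, or
\item a nonseparating incompressible surface of genus at most $(h+1)/2$.
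\end{enumerate}
\end{theorem}

Earlier results of this kind come with geometric or arithmetic hypotheses. Souto \cite{So}, Biringer \cite{Bi} and Biringer--Souto \cite{BS1} computed the ranks of mapping tori whose monodromy is complicated enough in terms of the genus of the fiber, and Namazi--Souto \cite{NS} treated handlebodies glued by high powers of a pseudo-Anosov map. Biringer--Souto \cite{BS2} bounded the genus of a hyperbolic manifold by a function of its rank and injectivity radius. Zevenbergen \cite{Ze} showed that rank equals genus for all but finitely many closed arithmetic hyperbolic $3$-manifolds of each rank. Theorem \ref{main} needs no such hypothesis, and its leading coefficient is optimal. On the other hand, we do not remove the error term or make $C$ explicit, and we do not bound the genus of a general Haken manifold.

Shalen \cite[Conjectures 4.2 and 4.3]{Sh} conjectured that the rank and genus of a hyperbolic $3$-manifold drop by at most one in a finite cover. Another old question, see \cite{Wa}, asks whether a degree one map can increase genus. A map of nonzero degree has finite index image in $\pi_1$, so for non-Haken targets Theorem \ref{main} settles both problems asymptotically.

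\begin{corollary}
Let $W\to M$ be a map of nonzero degree between closed, orientable $3$-manifolds, for instance a finite cover. If $M$ is non-Haken, then
$$\genus(M)\le(1+\epsilon)\rank(W)+C(\epsilon)\le(1+\epsilon)\genus(W)+C(\epsilon).$$
\end{corollary}

The theorem also turns lower bounds for the genus of embedded surfaces into lower bounds for rank, with the same leading constant. Let $M_\phi$ be the mapping torus of a pseudo-Anosov map of a closed genus $g$ surface, with translation distance $\tau$ in the curve complex. Bachman--Schleimer \cite{BaS} showed that $-\chi\ge\tau$ for every incompressible surface in $M_\phi$ other than the fiber, and for every Heegaard surface of genus at most $2g$. Similarly, if $M$ has a genus $g$ splitting of Hempel distance $d$, then every incompressible surface, and every Heegaard surface of genus less than $g$, has genus at least $d/2$ \cite{Ha,ST}.

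\begin{corollary}
With this notation,
\begin{align*}
\rank(M_\phi)&\ge(1-\epsilon)\min\{2g,\tau/2\}-C(\epsilon),\\
\rank(M)&\ge(1-\epsilon)\min\{g,d/2\}-C(\epsilon).
\end{align*}
\end{corollary}

In \cite{BS1}, the rank of $M_\phi$ is shown to be $2g+1$ once $\tau$ exceeds an unspecified function of $g$. The corollary gives rank $(2-o(1))g$ already at the Bachman--Schleimer threshold $\tau\ge4g$.

Our proof begins with a three-dimensional version of Stallings folding \cite{St}. A generating set gives a sequence of complexes mapping to $M$, starting with the empty set and ending with $M$, all with first $L^2$-Betti number at most about $k$. We then deform the entire sequence to a sequence of \emph{embedded} complexes, at almost no cost. This is in the spirit of Gabai's theorem that the singular and embedded Thurston norms agree \cite{Ga}, and of the conversion of homotopies of curves to isotopies by Chambers--Liokumovich \cite{CL}, although we use neither. The device of improving a one-parameter family by alternating between disjoint local moves is borrowed from Almgren and Pitts \cite{Pi}.

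\subsection*{Organization of the paper}
Section \ref{top} reduces Theorem \ref{main} to two propositions. Section \ref{prelim} sets up the complexes we use and proves two isoperimetric estimates. The first proposition, which gives a folding sequence with little self-overlap, is proved in Section \ref{folding}. The second, which removes the overlap and is the heart of the paper, is proved in Section \ref{uncrossing}. Section \ref{dentsection} proves a lemma needed in Section \ref{folding}.

\section{The proof of Theorem \ref{main}}\label{top}

Fix a closed, orientable hyperbolic $3$-manifold $M=\BH^3/\Gamma$. The ring $\BZ\Gamma$ embeds in a skew field $D$. This is a consequence of Agol's theorem \cite{Ag2} and work of Linnell; see \cite[\S3]{FL} or \cite[Theorem 5.1]{FS}.

A \emph{space over $M$} is a compact polyhedron $K$ with a map $f:K\to M$. Let $\tilde K\to K$ be the pullback of $\BH^3\to M$. Unless other coefficients are displayed, $H_i(K)$ denotes the homology of $D\otimes_{\BZ\Gamma}C_*(\tilde K)$, and $b_i(K)$ is its dimension over $D$. For Linnell's choice of $D$ these are the $L^2$-Betti numbers of $\tilde K$, but we only need linear algebra. A connected space over $M$ is \emph{null} if its fundamental group has trivial image in $\Gamma$, and \emph{essential} otherwise. Then $b_0(K)$ is the number of null components, and $\sum(-1)^ib_i(K)=\chi(K)$.

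For a closed surface, $\chi_-$ is the sum of $-\chi$ over all components other than spheres.

\begin{lemma}\label{chi}
If $N$ is a compact, orientable $3$-manifold over $M$ with no closed null components, then $\chi_-(\partial N)\le2b_1(N)$.
\end{lemma}

\begin{proof}
If $\partial N$ contains $s$ spheres, then $b_2(\partial N)\ge s$. Since $H_3(N,\partial N)$ has dimension $b_0(N)$, we get $s\le b_0(N)+b_2(N)$. As $b_3(N)=0$, it follows that $\chi_-(\partial N)=-2\chi(N)+2s\le2b_1(N)$.
\end{proof}

A \emph{sweepout} of $M$ is a sequence $\emptyset=A_0,\dots,A_n=M$ of compact $3$-dimensional submanifolds, each obtained from the previous one by an isotopy or by attaching or removing a handle. We do not require it to be increasing. Our goal is a sweepout with $b_1(A_i)\le k+o(k)$.

In \S\ref{blocks} we divide $M$ into small cells called blocks, and let $M_0$ be the complement of the deep Margulis tubes. A \emph{block complex} $K$ is a space over $M$ glued from copies of blocks. Its \emph{excess} $\ex(K)$ is its number of cells minus that of its image. Roughly, an \emph{$m$-bounded path} is a sequence of block complexes from $\emptyset$ to $M_0$ that are at most $m$-to-one and change over at most $m$ blocks at each step; see Definition \ref{bounded}.

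\begin{proposition}[Efficient folding, see \S\ref{folding}]\label{efficient}
For every $\epsilon>0$ there is some $m=m(\epsilon)$ as follows. If $M$ has a finite cover of rank $k$, there is an $m$-bounded path all of whose terms satisfy
$$b_1(K)\le(1+\epsilon)k+m,\qquad \ex(K)\le mk.$$
\end{proposition}

Replacing each $K$ by its image would raise $b_1$ by an amount comparable to $\ex(K)$. The point is that one can do much better.

\begin{proposition}[Uncrossing, see \S\ref{uncrossing}]\label{uncross}
For every $m$ and $\eta>0$ there is some $C=C(m,\eta)$ as follows. If there is an $m$-bounded path whose terms satisfy $b_1\le b$ and $\ex\le x$, then $M$ has a sweepout with $b_1(A_i)\le b+\eta x+C$ for all $i$.
\end{proposition}

The last ingredient is a variant of the argument of Casson--Gordon \cite{CG}.

\begin{lemma}\label{sweep}
If $M$ has a sweepout with $\chi_-(\partial A_i)\le2h-2$ for all $i$, then one of the conclusions (1)--(3) of Theorem \ref{main} holds.
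\end{lemma}

\begin{proof}
Suppose not. Every nonseparating surface then has $\chi_->h-1$. So if a two-sided surface with $\chi_-\le2h-2$ is null-homologous mod $2$, all its components separate.

To each connected, separating surface $F$ of genus at most $h$ we will assign one of its two sides $s(F)$, viewed as a mod $2$ chain. The assignment will commute with isotopies, and $s(F)$ will lie in every ball containing $F$. Moreover, if surgery on $F$ along a disk gives a surface with components $F_i$, and $N$ is the $2$-handle used, then we will have
\begin{equation}\label{side}
s(F)=N+\textstyle\sum_is(F_i).
\end{equation}
For a sphere, let $s(F)$ be the ball it bounds. We continue by induction on genus. At each stage, \eqref{side} for disks with inessential boundary follows from the other two properties. Indeed, the sphere that is split off bounds a ball. Either the other component is isotopic to $F$ across this ball and $N$, or $F\cup N$ lies in a ball, in which case both sides of \eqref{side} are chains in that ball with the same boundary.

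If $F$ has positive genus, it has a compressing disk, and we define $s(F)$ by \eqref{side}. We must check that all compressing disks give the same answer. Two disjoint ones do, as one sees by surgering along both and using induction. Any two on the same side of $F$ are joined by a sequence in which consecutive disks are disjoint. So we may assume that $F$ compresses on both sides, and that disks on opposite sides always meet.

Let $W$ be the union of the maximal compression bodies on the two sides of $F$. Then $\partial W$ has no compressing disk outside $W$, by maximality, and none inside, by \cite{CG}. So $\partial W$ consists of spheres. As $F$ is not a Heegaard surface of $M$, one of these bounds a ball containing $W$. Now $W$ contains compressing disks on both sides of $F$, and both select the side of $F$ lying in that ball. So $s(F)$ is well defined. A surface of positive genus in a ball compresses in that ball, so the other properties follow too.

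Finally, $A_i+\sum_{F\subset\partial A_i}s(F)$ is a mod $2$ cycle, so it is $0$ or $M$. By \eqref{side} it does not depend on $i$. But it is $0$ when $A_i=\emptyset$ and $M$ when $A_i=M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{efficient}, and then Proposition \ref{uncross} with $\eta=\epsilon/m$. This gives a sweepout with $b_1(A_i)\le(1+2\epsilon)k+C(\epsilon)$. Now use Lemmas \ref{chi} and \ref{sweep}, and rename $\epsilon$.
\end{proof}

\section{Preliminaries}\label{prelim}

Unless we say otherwise, $C$ denotes a universal constant that may change from line to line, and `bounded' means bounded by such a constant.

\subsection{Gluing}
All gluings below are along finite-to-one PL maps over $M$. The relative homology of a map is that of its mapping cylinder.

\begin{lemma}\label{glue}
(1) If $Q\to K$ and $Q\to L$ are maps with $H_1(L,Q)=0$, then $b_1(K\cup_QL)\le b_1(K)$.

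(2) Let $p_1,p_2:O\to K$ be maps with $O$ connected, and let $K'$ be obtained by identifying $p_1(x)$ with $p_2(x)$ for all $x$. Then $b_1(K')\le b_1(K)+1$. If $O$ is essential, or if $p_1(x)=p_2(x)$ for some $x$, then $b_1(K')\le b_1(K)$.
\end{lemma}

\begin{proof}
First glue using a cylinder $Q\times[0,1]$ or $O\times[0,1]$. This raises $b_1$ by at most $\dim H_1(L,Q)$ or $b_0(O)$, respectively. Collapsing the cylinder is a map with connected fibers, so it is surjective on fundamental groups and hence on $H_1$. In the last case, the loop $\{x\}\times[0,1]$ accounts for any new class, and it is collapsed.
\end{proof}

That essential identifications cost nothing is a familiar feature of $L^2$-Betti numbers; compare \cite{PT}. A \emph{fold} identifies two distinct cells that have the same image in $M$ and a point in common. Folds do not increase $b_1$. A complex admits no fold exactly when it is locally injective, and then we call it \emph{folded}.

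\subsection{Blocks}\label{blocks}
Fix $\mu>0$ much smaller than the Margulis constant. The $\mu$-thin part of $M$ consists of metric tubes whose $2$-neighborhoods are embedded and disjoint. Call those of radius at least $10$ \emph{deep}. By \cite{Br}, $M$ has a geodesic triangulation whose simplices are uniformly bilipschitz to the standard one near the complement of the deep tubes. Subdivide it finely, and then subdivide along polyhedral approximations to the boundaries of the deep tubes. This gives a geodesic triangulation $\CT$ of mesh at most $1/10$ and a full subcomplex $V$ such that
\begin{itemize}
\item $V$ is a union of solid tori, whose boundaries are radial graphs within distance $1/10$ of the boundaries of the deep tubes;
\item within distance $5$ of $M\setminus V$, the injectivity radius is bounded below and every unit ball meets boundedly many simplices.
\end{itemize}

The $3$-cells of the dual cell structure are \emph{blocks}, and its $2$-cells are \emph{faces}. Two blocks that meet share a face, and any union of blocks is a submanifold. A block is \emph{thin} if it is dual to a vertex of $V$, and \emph{thick} otherwise. Let $M_0$ be the union of the thick blocks. The thin blocks form solid tori, which we simply call \emph{tubes}.

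The boundary of a deep tube is a flat torus containing a closed geodesic of bounded length that is essential in $M$. So each component of $\partial M_0$ either has boundedly many cells, or is cut into annuli with boundedly many cells by disjoint edge loops that are essential in $M$. We call these loops \emph{rings}.

A \emph{block complex} is a quotient of a finite disjoint union of copies of blocks, obtained by identifying closed cells with the same image. The same definition makes sense over any cover of $M$. A folded block complex is a $3$-manifold. A face of $K$ is \emph{exposed} if its image separates two thick blocks and all blocks of $K$ containing it lie on one side. We write $|K|$ for the number of exposed faces. Identifications increase neither $|K|$ nor $\ex(K)$.

If we glue block complexes along a subpolyhedron, we always go on to identify the cells whose interiors have been made to meet; this is a sequence of folds. The \emph{envelope} of a space $Z$ over $M$ has one copy of a block for each component of its preimage in $Z$, with two copies glued along a face when the components meet. The natural map from $Z$ to its envelope is surjective on $\pi_1$. If $Z$ maps into $M_0$, or into a tube, we can form the envelope using only thick, or only thin, blocks.

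\begin{definition}\label{bounded}
Retriangulate the interiors of some components of $V$, and let $M'$ be the union of these components with the closure of $M\setminus V$. A sequence of block complexes $\emptyset=K_0,\dots,K_n=M_0$ over the interior of $M'$ is an \emph{$m$-bounded path} if the triangulation of $M'$ has valence at most $m$, each $K_i$ has at most $m$ copies of each block, and $K_i$ and $K_{i+1}$ are isomorphic over the complement of at most $m$ blocks.
\end{definition}

A \emph{thick complex} is a block complex $K$ using only thick blocks. Let $F_K$ be its part over $\partial M_0$, and set
$$\beta(K)=\dim\operatorname{coker}\big(H_1(F_K)\to H_1(K)\big).$$
A \emph{completion} of $K$ is a space $\hat K\supset K$ over $M$ such that the closure of $\hat K\setminus K$ maps into the tubes.

\begin{fact}\label{completion}
$\beta(K)$ is the minimum of $b_1(\hat K)$ over all completions.
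\end{fact}

\begin{proof}
Mayer--Vietoris gives $\beta(K)\le b_1(\hat K)$. Each component $F$ of $F_K$ lifts to the cover of its tube corresponding to the image of $\pi_1F$. This cover is a solid torus $W_F$ if $F$ is essential. Otherwise the lift lies in a ball $W_F$. Then $H_1(W_F)=0$ and $H_0(F)\cong H_0(W_F)$, so attaching all the mapping cylinders of $F\to W_F$ gives equality.
\end{proof}

In particular, Lemma \ref{glue}(2) also holds for $\beta$.

\subsection{Two isoperimetric estimates}
Let $Y=\BH^3/\Lambda$, where $\Lambda<\Gamma$ is trivial or cyclic, and lift the blocks and tubes to $Y$. The distance to a point of $\BH^3$, or to the core geodesic of $Y$, has Laplacian at least $2$. So the volume of a compact region of $Y$ is at most the area of its boundary.

\begin{lemma}\label{cheeger}
Let $u\ge0$ be a function on the blocks of a folded thick complex over $Y$. Then $\sum u\le C\sum|\nabla u|$, where $\nabla u$ is the jump of $u$ across a face not over $\partial M_0$, and $u$ is taken to be $0$ beyond an exposed face.
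\end{lemma}

\begin{proof}
Summing over fibers and then taking level sets, we may assume that $u$ is the indicator of a finite union $A$ of thick blocks of $Y$, with $q$ exposed faces. Let $V^+$ be the preimage of the $1$-neighborhood of the deep tubes. Replace $A\cap V^+$ by the union of the radial segments from $A\cap\partial V^+$ to the cores. Radial projection contracts exponentially, so the resulting region has boundary area at most $Cq$, and hence volume at most $Cq$. Each block of $A$ is within bounded distance either of an exposed face or of a ball of definite volume in $A\setminus V^+$. So $A$ has at most $Cq$ blocks.
\end{proof}

The next lemma is related to the linear bound for volumes of convex hulls in \cite{BE}.

\begin{lemma}\label{hull}
Let $Q$ be a subcomplex of a block complex over $Y$, with $q$ cells that do not map into the tubes. Then $Q\to Y$ factors through a block complex $Q'$ with at most $Cq$ thick blocks, such that
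$$H_1(Q')=0,\qquad H_1(Q',Q)=0,$$
and $H_1(Q';\BZ)\to H_1(Y;\BZ)$ is injective.
\end{lemma}

\begin{proof}
We treat each null component of $Q$ separately, lifting it to $\BH^3$, and we treat all essential components together. So we may assume that either $Y=\BH^3$ and $Q$ is connected, or all components of $Q$ are essential. It then suffices to find a connected $Q'$ of the right size with $\pi_1Q'\cong\pi_1Y$. If $q=0$, a thin envelope of a ball or solid torus in a tube will do, so assume $q>0$.

Let $G\subset Y$ be the union of the images of the $q$ closed cells. In each tube that $G$ meets, join all components of the intersection to a common point. Use arcs that first go a distance about $1$ into the tube and then follow a geodesic. If $Q$ meets a tube that is a solid torus, add its core to $G$ and take the common point there. Now $G$ consists of at most $Cq$ geodesic simplices, and its part within distance $1$ of the thick blocks is covered by $Cq$ unit balls. Also, $G$ is connected in the first case, and has only essential components in the second.

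Let $H\subset Y$ be the quotient by $\Lambda$ of the closed convex hull of the preimage $\tilde G\subset\BH^3$. It has at most $Cq$ extreme points. By Gauss--Bonnet, the area of $\partial H$ is at most $Cq$, counting both sides if $H$ is flat. Hence the volume of $H$ is also at most $Cq$.

Let $x\in H$ be at distance more than $1$ from $G$, and work in $\BH^3$. We claim that $H\cap B(x,1)$ contains a totally geodesic disk of definite radius. Otherwise it is very close to a segment, which must cross the ball since there are no extreme points inside. The plane through $x$ perpendicular to this segment then meets $H$ only near $x$. So it misses $\tilde G$, and has points of $\tilde G$ on both sides. This is impossible if $\tilde G$ is connected. In the second case, every component of $\tilde G$ accumulates at both ends of the axis of $\Lambda$. So the plane contains the axis, which lies in $H$, again a contradiction.

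By following perpendiculars to this disk, we see that $B(x,2)$ contains a definite amount of the volume of $H$ or of the area of $\partial H$. Therefore $H$ meets at most $Cq$ thick blocks. A thick block is a union of boundedly many convex simplices, so the envelope of $H$ has at most $Cq$ thick blocks.

For each tube meeting $Q$, take the thin envelope of a ball in it containing the relevant parts of $Q$ and $G$, or the whole tube if it is a solid torus. Glue this to the envelope of $H$ along the part of $G$ in the tube. That part is connected and carries the fundamental group of the tube, so $\pi_1H\cong\pi_1Y$ surjects onto the fundamental group of the result $Q'$.
\end{proof}

\section{Efficient folding sequences}\label{folding}

In this section we prove Proposition \ref{efficient}. An \emph{elementary operation} on a thick complex adds a disjoint block or identifies two cells with the same image. It changes $\beta$, $|\cdot|$ and $\ex$ by bounded amounts. Two thick complexes are \emph{$c$-adjacent} if each is obtained from a common complex by at most $c$ elementary operations. A \emph{$c$-path} is a sequence in which consecutive terms are $c$-adjacent.

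\subsection{Bypassing a term}\label{bypass}
Let $K',K,K''$ be consecutive terms of a $c$-path, and let $A',A''$ be the two common complexes. Apart from at most $C(c)$ exceptional cells, the cells of these five complexes correspond bijectively.

If an exceptional cell meets a large number of blocks, depending on $c$, then by the pigeonhole principle two non-exceptional blocks with the same image share a vertex in both $A'$ and $A''$. These can be folded in all five complexes. Otherwise, deleting all blocks that meet exceptional cells removes at most $C(c)$ blocks. What is left is a subcomplex $K^\circ$ common to all five complexes, attached to the rest along a set $\Delta$ of at most $C(c)$ of its blocks.

So we can either fold all five complexes at once, or apply to all of them any \emph{move} $K\mapsto K_*$ that identifies cells of $K^\circ$ or alters $K^\circ$ away from $\Delta$. If each complex is $c$-adjacent to its altered version, we get a new $c$-path by replacing
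$$K',K,K''\qquad\text{with}\qquad K',K'_*,K_*,K''_*,K''.$$
We call this \emph{bypassing} $K$. Suppose that we always bypass a term of maximal complexity, for some well-ordered complexity, and that the three new terms have complexity less than that maximum. Then the process terminates.

\begin{lemma}[see \S\ref{dentsection}]\label{dent}
There are universal constants $c,C$ as follows. Let $K^\circ$ be a thick complex and $\Delta$ a set of its blocks, with
$$|K^\circ|>C\,(\beta(K^\circ)+\#\Delta+1).$$
Then there is a move such that, for every thick complex $K\supset K^\circ$ whose other blocks meet $K^\circ$ only in $\Delta$, the complex $K_*$ is $c$-adjacent to $K$, we have $\beta(K_*)\le\beta(K)$, and $(|K_*|,\ex(K_*))<(|K|,\ex(K))$ lexicographically.
\end{lemma}

\subsection{The proof of Proposition \ref{efficient}}
Let $\hat M\to M$ be a finite cover of rank $k$, and let $\hat M_0$ be the preimage of $M_0$.

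\smallskip
\noindent\emph{Step 1: a $c$-path from $\emptyset$ to $\hat M_0$ with $\beta\le k$.}
Represent $k$ generators of $\pi_1\hat M$ by closed chains of blocks based at one block, and build this complex one block at a time. Then alternately fold completely and attach a new block along every face that lies in only one block. These operations are surjective on $\pi_1$, so $b_1\le k$ throughout.

The direct limit is locally injective and has no boundary. So it is a cover of $M$, namely $\hat M$. Its finitely many blocks and face gluings all appear at a finite stage, so the process reaches $\hat M$. Discarding the thin blocks from every term and using Fact \ref{completion} gives the desired path, with $c$ universal.

\smallskip
\noindent\emph{Step 2: arranging that $|K|\le Ck$.}
Take a term maximizing $(|K|,\ex(K))$. If $|K|>Ck$, then \S\ref{bypass} and Lemma \ref{dent} let us bypass it without increasing $\beta$. Note that the endpoints have no exposed faces. We repeat until $|K|\le Ck$ for all terms.

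\smallskip
\noindent\emph{Step 3: arranging also that $\ex(K)\le Ck$.}
The \emph{pair complex} of a folded complex $K$ has a block for each ordered pair of distinct blocks of $K$ with the same image. Two pairs are glued along a face when both coordinates are. Call $K$ \emph{closed} if it is folded and all components of its pair complex are null. We claim that then
\begin{equation}\label{exbound}
\ex(K)\le C|K|.
\end{equation}
For a block of $M$ with $n$ copies in $K$, give each pair over it the value $u=1/n$. The sum of $u$ over these pairs is $n-1$. Consider a face of $M$ with $a$ unexposed copies and $e_\pm$ exposed copies having a block on the $\pm$ side, so that $n_\pm=a+e_\pm$. It contributes at most
$$a(a-1)\,|1/n_+-1/n_-|+2e_++2e_-\le3(e_++e_-)$$
to $\sum|\nabla u|$, where the first term is omitted if $a=0$. The pair complex lifts to $\BH^3$, so Lemma \ref{cheeger} bounds the number of excess blocks by $C|K|$. Every other cell of $K$ lies either in an exposed face or in copies of all the thick blocks around its image. This proves \eqref{exbound}.

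Every thick complex $K$ has a canonical closed quotient $\bar K$, through which all closed quotients factor. To construct it, fold completely; if the pair complex has an essential component, identify one of its pairs; and repeat. Such an identification raises $\beta$ by at most $1$. The subsequent folding identifies the whole component, after which $\beta$ is at most its previous value, by Lemma \ref{glue}. So $\beta\le\beta(K)+1$ throughout and $\beta(\bar K)\le\beta(K)$.

If $K$ is obtained from $A$ by $c$ elementary operations, we pass from $\bar A$ to $\bar K$ by performing the same operations and then closing up. Along the way, $\ex\le\ex(\bar A)+C$. By \eqref{exbound}, the closed quotient of $\hat M_0$ is $M_0$. So we obtain a path from $\emptyset$ to $M_0$ with
$$\beta\le k+C,\qquad |K|\le Ck,\qquad\ex(K)\le Ck.$$

\noindent\emph{Step 4: bounding the multiplicity.}
Choose $R=R(\epsilon)$ so that $2\ex(K)/R\le\epsilon k/2$ for all terms, and regard the path as a $c$-path for a large $c=c(R)$. Let $m_0=m_0(R)$ be much larger still. Among the terms having more than $m_0$ copies of some block, take one of maximal excess. We bypass it by a move that reduces the excess and does not increase $|K|$, the multiplicities, or $\beta+2\ex/R$.

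If a common fold is available, we use it. Otherwise $K^\circ$ is defined and folded, and has many copies of one block. If many of these lie in components with fewer than $R$ blocks, delete one such component that misses $\Delta$. If not, two distinct copies correspond under an isomorphism over $M$ between connected subcomplexes with $R$ blocks. Identify these subcomplexes. This raises $\beta$ by at most $1$. Since $K^\circ$ is folded, the isomorphism fixes no block, so the excess drops by at least $R/2$.

In the end, all terms have at most $m_0$ copies of each block and $\beta\le(1+\epsilon/2)k+C$. The bounds on $|K|$ and $\ex(K)$ persist.

\smallskip
\noindent\emph{Step 5: replacing $\beta$ by $b_1$.}
Fix a large integer $s=s(\epsilon)$, and let $T$ be a component of $\partial M_0$. If $T$ has more than $2s$ rings, a \emph{stretch} is a union of at most $2s$ consecutive annuli between rings. Otherwise, $T$ itself is the only stretch. In this step, `bounded' means in terms of $\epsilon$.

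Let $K$ be a term, and let $F$ be a component of the part of $F_K$ over some stretch, with $H_1(F)\neq0$. It has boundedly many cells. Attach boundedly many disks of bounded size, mapping into $T$, that kill the kernel of $\pi_1F\to\pi_1T$. The resulting group is a subgroup of $\BZ^2$, so $H_1$ now vanishes unless the group is generated by a multiple of the meridian. In that case the stretch is $T$, and the meridian has bounded length. We then retriangulate that component of $V$ with boundedly many simplices, once and for all, and attach one more disk in the tube.

Do this for all $F$, by a rule depending only on $F\to T$, and replace the disks by their envelopes. Call the result $K^+$. Each $F$ above meets an exposed face or contains a cell with another copy, since otherwise it is a copy of the stretch and has $H_1=0$. So $\ex(K^+)\le mk$, and the $K^+$ form an $m$-bounded path, for some $m=m(\epsilon)$.

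It remains to estimate $b_1(K^+)$. A null component of the preimage of a ring in $F_K$ meets an exposed face, since otherwise one could follow the ring inside it until it closed up. So there are at most $C|K|$ such components, over all rings. By averaging, we can cut $\partial M_0$ into stretches along rings that account for at most $C|K|/s$ of them. By Mayer--Vietoris, the image of $H_1(F_K)$ in $H_1(K^+)$ has dimension at most $C|K|/s$. As $H_1(K)\to H_1(K^+)$ is onto,
$$b_1(K^+)\le\beta(K)+C|K|/s\le(1+\epsilon)k+C$$
when $s$ is large. This proves Proposition \ref{efficient}. \qed

\section{Uncrossing}\label{uncrossing}

We now prove Proposition \ref{uncross}. No geometry is needed. We work in the triangulated manifold $M'$ of Definition \ref{bounded}, and constants may depend on $m$ and $\eta$.

\subsection{Admissible spaces}
A \emph{generic immersion} is a proper, locally injective PL map from a $3$-manifold $N$ to an open subset of $M$, such that $\partial N$ is in general position with respect to $\CT$ and its sheets cross each other like coordinate planes. An \emph{overlap} is a component of
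$$\{(p,q)\in N\times N: p\ne q,\ f(p)=f(q)\}.$$
It is a $3$-manifold. A \emph{facet} is a component of the part of $\partial N$ over an open tetrahedron, with the double points of $\partial N$ removed.

We will fix a finite set of \emph{marks} in $M$, including a point in each open tetrahedron. A generic immersion is \emph{marked} if every facet contains a point over a mark, and no double point of $\partial N$ lies over a mark. In that case,
\begin{equation}\label{marks}
\text{every overlap over an open tetrahedron contains a pair over a mark.}
\end{equation}
Indeed, such an overlap either covers the tetrahedron or has an entire facet in its boundary.

\begin{definition}
A space $K$ over $M$ is \emph{admissible} if it is locally injective over each open tetrahedron, and over each open vertex star it is a quotient of a marked generic immersion. Its \emph{weight} is
$$w(K)=\sum_{\text{marks }x}\max\{\#f^{-1}(x)-1,\,0\}.$$
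\end{definition}

If a quotient of a generic immersion is locally injective, the set of identified pairs is open and closed, so it is a union of overlaps. Each local sheet of the quotient is then a union of half-spaces or balls in general position, and each facet of the quotient contains an old facet. So a locally injective quotient of a marked generic immersion is again a marked generic immersion.

If $U$ is a union of closed tetrahedra, to \emph{fold $K$ over $U$} we subdivide so that $f$ is simplicial, and fold simplices over $U$ for as long as possible. This preserves admissibility, and makes $K$ a marked generic immersion over every open star contained in $U$.

Let us make the given path admissible. For each block, choose $m$ small regular neighborhoods of it, with all the boundary spheres in general position and of bounded PL complexity. Choose them so that two of these balls meet only if their blocks do, and then in a connected set, and so that a union of balls is a regular neighborhood of the union of the blocks. Put a mark in every facet of the whole arrangement of spheres.

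Given a term $K$, assign different balls to different copies of each block. Glue two balls along their intersection whenever the two blocks meet in $K$, and then fold over each tetrahedron. Since $K$ maps $\pi_1$-surjectively to the result, $b_1$ does not increase. A mark can have two preimages only near a cell with two copies in $K$, so $w\le C(m)\ex(K)$. Keeping the assignments unchanged wherever possible, we get a sequence of admissible spaces in which consecutive terms agree outside boundedly many tetrahedra. It starts at $\emptyset$ and ends at a regular neighborhood of $M_0$. After dividing $\eta$ by $C(m)$, it suffices to prove Proposition \ref{uncross} for this sequence, with $w$ in place of $\ex$.

\subsection{Minimal identifications}
Suppose that an admissible space $K$ is a generic immersion over an open set. A \emph{gluing relation} there is a nonempty, compact union $\CR$ of overlaps that, together with the diagonal, is an equivalence relation. The following lemma is what lets us avoid triple points.

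\begin{lemma}\label{minimal}
If $\CR$ is a minimal gluing relation, then either $H_1(K/\CR,K)=0$, or $\CR$ consists of a null overlap $O$ and its transpose, and the two projections $p_1,p_2:O\to K$ are embeddings with disjoint images.
\end{lemma}

\begin{proof}
Let $T$ be the first relative integral homology of $\tilde K\to\widetilde{K/\CR}$. It is a $\BZ\Gamma$-module, and $H_1(K/\CR,K)=D\otimes_{\BZ\Gamma}T$, since relative $H_0$ vanishes. For related points $p,q\in\tilde K$, let $t(p,q)\in T$ be the class of the arc from $p$ to $q$ through the mapping cylinder. These classes generate $T$. They are equivariant and locally constant in $(p,q)$, and
$$t(p,q)+t(q,r)=t(p,r).$$
So the pairs whose class lies in a given submodule form an equivalence relation that is a union of overlaps and the diagonal. By minimality, \emph{each} $t(p,q)$ with $p\neq q$ generates $T$.

If a generator has nonzero annihilator, then $D\otimes T=0$. Otherwise $T\cong\BZ\Gamma$, and augmentation sends every $t(p,q)$ with $p\ne q$ to $\pm1$. By parity, no equivalence class has three points. Also, no $\gamma\neq1$ fixes a generator and no $\gamma$ negates one. So an overlap in $\CR$ is null and differs from its transpose. The lemma follows.
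\end{proof}

\subsection{Resolving an overlap}
Suppose we are in the second case of Lemma \ref{minimal}. Write $\partial O=P_1\cup P_2$, where $P_i$ is the set of points that $p_i$ sends to boundary points of $K$. The surfaces $P_1$ and $P_2$ meet along a set $\CC$ of circles. If one of them is empty, then some $p_i(O)$ is a component of $K$, and we simply delete it. So assume that both are nonempty.

Let $K_\emptyset$ be the closure of $K\setminus(p_1(O)\cup p_2(O))$. It contains $p_2(P_1)$ and $p_1(P_2)$, and thus two copies of each circle $c\in\CC$. For $J\subset\CC$, let $K_J$ be obtained from $K_\emptyset$ by joining the two copies of each $c\in J$ with an annulus.

Up to homotopy equivalence, $K_J$ can be realized inside $K/\CR$. Near $c$, the space $K/\CR$ consists of three quadrants, of which $O$ is the middle one. Remove $O$. If $c\in J$, leave behind a thin collar of $c$ in $O$, joining the other two quadrants. If $c\notin J$, round off their corners so that they become disjoint. In either case we have just smoothed a double curve of the boundary. If this is done close enough to $c$, then $K_J$ is admissible. By \eqref{marks} we have $w(K_J)<w(K)$, and $w(K_J)$ is independent of $J$.

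\begin{lemma}\label{resolve}
There is some $J\subset\CC$ with $b_1(K_J)\le b_1(K)$.
\end{lemma}

\begin{proof}
The annulus for $c$ consists of a $1$-cell and a $2$-cell, whose boundaries give vectors in $H_0(K_\emptyset)$ and $H_1(K_\emptyset)$. Let $r_0(J)$ and $r_1(J)$ be the dimensions spanned by these vectors, for $c\in J$. These are rank functions of matroids on $\CC$, and
\begin{equation}\label{matroid}
b_1(K_J)=b_1(K_\emptyset)+\#J-r_0(J)-r_1(J).
\end{equation}
If $J$ is independent in both matroids, then $b_1(K_J)=b_1(K_\emptyset)-\#J$. By Edmonds' matroid intersection theorem \cite[Theorem 41.1]{Sc}, the largest such $J$ has size $\min(r_0(J_0)+r_1(J_1))$, where the minimum is over partitions $\CC=J_0\sqcup J_1$. So we must show that for every partition,
\begin{equation}\label{edmonds}
r_0(J_0)+r_1(J_1)\ge b_1(K_\emptyset)-b_1(K).
\end{equation}

By excision, $H_*(K,K_\emptyset)=H_*(O,P_2)\oplus H_*(O,P_1)$. This vanishes in degree $3$, and its Euler characteristic is $2\chi(O)-\chi(\partial O)=0$. So if $\kappa$ is the dimension of the kernel of $\partial:H_2(K,K_\emptyset)\to H_1(K_\emptyset)$, then
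\begin{equation}\label{kappa}
b_1(K_\emptyset)-b_1(K)=b_0(K_\emptyset)-b_0(K)-\kappa.
\end{equation}

For a space $L$ over $M$, let $H^0(L)$ be the space of locally constant functions $a:\tilde L\to D$ with $a(\gamma x)=a(x)\gamma^{-1}$. It has dimension $b_0(L)$. Fix a lift of $O$, and orient $\partial O$ as a boundary. Each component $F$ of $P_1$ or $P_2$ has a copy in $\tilde K_\emptyset$. So any $a\in H^0(K_{J_0})$ defines a $2$-chain
$$z(a)=\sum_Fa(F)\otimes[F]$$
on $\partial O$, whose boundary is supported on the circles of $J_1$. Let
$$\psi(a)=p_1z(a)-p_2z(a)\in H_2(K,K_\emptyset).$$
Then $\partial\psi(a)$ is a combination of the classes $p_1c-p_2c$ with $c\in J_1$. So $\partial\circ\psi$ has rank at most $r_1(J_1)$.

The chain $z(a)$ vanishes in $H_2(O,P_2)$ only if it agrees on $P_1$ with a multiple of $[\partial O]$, that is, only if $a$ is constant on $P_1$. The same holds with the indices exchanged. So if $\psi(a)=0$, then $a$ extends over both copies of $O$, and hence $\dim\ker\psi\le b_0(K)$. As $b_0(K_{J_0})=b_0(K_\emptyset)-r_0(J_0)$, we get
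$$\kappa\ge b_0(K_\emptyset)-r_0(J_0)-b_0(K)-r_1(J_1).$$
Together with \eqref{kappa}, this is \eqref{edmonds}.
\end{proof}

Which $J$ works depends on the homology of all of $K$, so we will need to change our minds. Suppose that any number of overlaps, lying over disjoint parts of $M$, are resolved at once, and let $\CC$ be the set of all their circles. Formula \eqref{matroid} still holds.

\begin{lemma}\label{augment}
From any $J\subset\CC$ one can reach a set minimizing $b_1(K_J)$ by adding or removing one circle at a time, with $b_1$ never exceeding its initial value by more than $1$.
\end{lemma}

\begin{proof}
By \eqref{matroid}, removing a circle that depends on the others in either matroid does not increase $b_1$. So we may assume that $J$ is independent in both, and the minimum is attained at the largest such sets. If $J$ is not largest, the matroid intersection algorithm \cite[\S41.2]{Sc} gives a shortest augmenting path $y_0,x_1,y_1,\dots,x_l,y_l$, with $x_i\in J$ and $y_i\notin J$. As the path has no shortcuts, the unique matching lemma \cite[Theorem 39.13]{Sc} shows that each set
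$$(J\setminus\{x_1,\dots,x_i\})\cup\{y_0,\dots,y_{i-1}\}$$
is independent in both matroids, and so is the last one with $y_l$ added. We pass through these sets, always removing before adding, and repeat.
\end{proof}

\subsection{Local moves}
Let $K$ be admissible, and let $x$ be a mark with at least two preimages. Let $U$ be the combinatorial ball around $x$ of radius $\lceil1/\eta\rceil+10$. We define a \emph{move at $x$}.

First fold over $U$. If this lowers the weight, stop. Otherwise, consider the further quotient obtained by identifying two points over $x$ and folding over $U$ again. The set of points of $M$ over which new identifications occur is connected. If it comes within distance $4$ of the complement of $U$, then by \eqref{marks} the weight drops by at least $1/\eta$, while $b_1$ rises by at most $1$. In that case, pass to this quotient.

Otherwise, the new identifications form a gluing relation well inside $U$. Choose a minimal gluing relation $\CR$ contained in it. In the first case of Lemma \ref{minimal}, pass to $K/\CR$. In the second case, resolve the overlap, but leave $J$ unspecified.

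The move depends only on the part of $K$ over $U$, and changes nothing elsewhere. A \emph{provisional space} is the result of applying moves with far apart regions $U$ to an admissible space. It becomes an admissible space once $J$ is chosen, and we define its $b_1$ to be the minimum over all choices. Applying Lemmas \ref{glue}, \ref{minimal} and \ref{resolve} to a minimizing choice gives:

\begin{fact}\label{move}
Applying one more move to a provisional space lowers $w$ and does not increase $b_1+\eta w$.
\end{fact}

Moves never add preimages of marks, and each one removes a preimage of a mark in $U$. So in any succession of moves applied to a term of the original sequence, a given tetrahedron is affected only boundedly many times. Hence all the spaces that arise can be triangulated, with $f$ affine on simplices, using boundedly many simplices over each tetrahedron.

Fix $c$ larger than the number of tetrahedra in any $U$, and large enough that consecutive terms of the original sequence agree outside $c$ tetrahedra. From now on, a \emph{path} is a sequence of spaces obtained by moves from the original terms, with the original endpoints, in which consecutive terms agree outside $c$ tetrahedra. At each step of a path, $b_1$ and $w$ change by bounded amounts.

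\subsection{The proof of Proposition \ref{uncross}}

\begin{lemma}\label{stage}
There is a constant $C_1$ such that for every $j\ge1$ there is some $w_0(j)$ as follows. A path whose maximal weight is at least $w_0(j)$ can be replaced by one whose maximal weight is smaller by at least $j$, while the maximum of $b_1+\eta w$ increases by at most $C_1$.
\end{lemma}

The important point is that $C_1$ does not depend on $j$.

\begin{proof}
Let $K_0,\dots,K_n$ be the path and $W$ its maximal weight. For each $i$ in turn, we choose a set $S_i$ of moves. If $K_i$ and $K_{i+1}$ both have weight at most $W-j$, let $S_i=\emptyset$. Otherwise, let $S_i$ consist of $j$ moves whose regions are far from each other, from those of $S_{i-1}$, and from the tetrahedra over which $K_i$ and $K_{i+1}$ differ. This is possible if $W$ is large in terms of $j$, and these moves apply to both $K_i$ and $K_{i+1}$. Put $S_{-1}=S_n=\emptyset$.

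Write $K+S$ for the provisional space obtained by applying the moves of $S$ to $K$. Form the sequence
$$\cdots,\ K_i+S_{i-1},\ \dots,\ K_i+S_{i-1}+S_i,\ \dots,\ K_i+S_i,\ K_{i+1}+S_i,\ \cdots$$
in which moves are applied or undone one at a time. By Fact \ref{move}, all of its terms have weight at most $W-j$, and the maximum of $b_1+\eta w$ has not increased.

It remains to choose the sets $J$. Suppose we have reached a minimizing choice for one provisional space. Pass to the next one, keeping the same choice at all the overlaps that the two have in common. This changes the space over at most $c$ tetrahedra, so it raises $b_1+\eta w$ by a bounded amount. Now use Lemma \ref{augment} to reach a minimizing choice for the new provisional space. Each of these steps takes place over a single region $U$. Since we return to a minimizing choice every time, the errors do not accumulate.
\end{proof}

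Our initial path has $b_1\le b$ and $w\le x$. Take $j\ge C_1/\eta$ and apply Lemma \ref{stage} at most $x/j$ times. We get a path with
$$w\le w_0(j),\qquad b_1\le b+\eta x+C_1x/j\le b+2\eta x.$$

By \eqref{marks}, a term $K$ of this path is injective over each open tetrahedron in which no mark has two preimages. If this holds for all tetrahedra around a point, then $K$ is injective over that point too, since two sheets of a generic immersion through a point overlap in open sets arbitrarily close to it. So $K$ is injective outside boundedly many tetrahedra, and $b_1(f(K))\le b_1(K)+C$.

Consecutive images differ by adding and removing boundedly many cells, which we do one at a time. Their regular neighborhoods then differ by attaching and removing handles. Finally, fill in the tubes with $2$-handles and $3$-handles, which does not increase $b_1$. This is a sweepout with $b_1\le b+2\eta x+C$. Renaming $\eta$ proves Proposition \ref{uncross}. \qed

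\section{The proof of Lemma \ref{dent}}\label{dentsection}

The idea is that a boundary with large area and little topology contains a piece $\Sigma$ with cyclic fundamental group image and short frontier. We fill in the region that $\Sigma$ cuts off. If $\Sigma$ was a dent, this reduces the area. If it was a bump, we then remove the bump.

\begin{proof}[Proof of Lemma \ref{dent}]
If $K^\circ$ is not folded, a fold is the desired move. Next, suppose that some component $F$ of $F_{K^\circ}$ does not embed in the space $W_F$ of Fact \ref{completion}. Then two cells of $F$ with the same image are joined by a path in $F$ that maps to a null loop. Identifying them lowers the excess. It does not increase $\beta$, since the new loop lies over $\partial M_0$.

So we may assume that gluing the $W_F$ to $K^\circ$ gives a $3$-manifold $N$ with $b_1(N)=\beta(K^\circ)$. The exposed faces of $K^\circ$ form a subsurface of $\partial N$, and $\chi_-(\partial N)\le2\beta(K^\circ)$ by Lemma \ref{chi}.

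\smallskip
\noindent\emph{Step 1: finding $\Sigma$.}
Fix a small universal $\delta>0$. The constants $C$ below do not depend on $\delta$, but `bounded' now means in terms of $\delta$.

The adjacency graph of the exposed faces has valence at most $C$ and embeds in $\partial N$. A graph with $v$ vertices on a genus $g$ surface can be made planar by deleting $C\sqrt{gv}$ vertices \cite{DV}. A planar graph can be cut into components of size at most $t$ by deleting $Cv/\sqrt t$ vertices \cite{LT}. Apply this to each component of $\partial N$ with more than $t$ exposed faces. We divide the exposed faces into connected \emph{pieces} of at most $t$ faces, by cutting along at most
$$C\sqrt{\beta(K^\circ)\,|K^\circ|}+C|K^\circ|/\sqrt t$$
edges. This is less than $\delta|K^\circ|/4$ if $t=t(\delta)$ and the constant in the lemma are large. Then at least $|K^\circ|/2t$ pieces $\Sigma$ satisfy
$$q\le\delta|\Sigma|,$$
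where $|\Sigma|$ is the number of faces and $q$ is the number of edges of $\partial\Sigma$ not over $\partial M_0$.

If $\pi_1\Sigma$ has noncyclic image in $\Gamma$, then $\Sigma$ together with its complementary disks has negative Euler characteristic. So there are at most $\chi_-(\partial N)$ such pieces. The number of pieces within any fixed distance of $\Delta$ is at most a constant times $\#\Delta$. Hence we can choose $\Sigma$ with $q\le\delta|\Sigma|$, such that the image $\Lambda$ of $\pi_1\Sigma$ is trivial or cyclic, and so far from $\Delta$ that the bounded constructions below do not reach $\Delta$. Let $Y=\BH^3/\Lambda$.

\smallskip
\noindent\emph{Step 2: filling in.}
Let $\Sigma'$ be obtained by attaching to each face of $\Sigma$ a copy of the block behind it. This maps to $K^\circ$ and lifts to $Y$. Let $Q'$ be given by Lemma \ref{hull} for $\partial\Sigma$, and set $L=\Sigma'\cup_{\partial\Sigma}Q'$. Then $H_1(L,\Sigma')=0$. Since $\partial\Sigma$ bounds in $Y$, it bounds in $Q'$. So adding a chain in $Q'$ to $\Sigma$ gives a mod $2$ cycle $z$ in $L$.

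We use a tower of infinite cyclic covers, as in Howie's version \cite{Ho} of Papakyriakopoulos' construction. Let $E$ be the union of the image of $L$ in $Y$ with all compact complementary regions. Then $H_2(E;\BF_2)=0$, and $\partial E$ lies in the image of $L$. If $H_1(E,L;\BQ)\ne0$, then $L$ lifts to a connected infinite cyclic cover of $E$. The second mod $2$ homology of this cover is a submodule of a free $\BF_2[u^{\pm1}]$-module on which $u-1$ acts surjectively, so it vanishes. Replace $E$ by the image of the lift, together with the compact complementary regions that miss the boundary of the cover. It has the same two properties.

The image of $L$ gains cells at each stage. For otherwise the class defining the cover would vanish on $\partial E$, and so come from $H^1(E,\partial E;\BZ)\cong H_2(E;\BZ)=0$. So we end with a folded complex $E$ over $Y$ such that
$$H_1(E,L;\BQ)=0,\qquad H_2(E;\BF_2)=0,$$
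and $\partial E$ lies in the image of $L$. By Lemma \ref{cheeger}, $E$ has boundedly many thick blocks. The rank of a matrix over $\BQ\Lambda\subset D$ is at least the rank of its augmentation. So $H_1(E,L)=0$ with coefficients in $D$ as well, and hence $H_1(E,\Sigma')=0$.

Let $E_0$ be the component of the union of the thick blocks of $E$ that contains the image of $\Sigma'$, and put $K_1=K\cup_{\Sigma'}E_0$. Gluing $E$ to a completion of $K$ and using Lemma \ref{glue}, we get $\beta(K_1)\le\beta(K)$.

\smallskip
\noindent\emph{Step 3: folding.}
We now fold $K_1$, keeping the same name for the result. Call an exposed face of $K$ \emph{lost} if its image in $K_1$ is not exposed, or is also the image of another exposed face of $K$. Every exposed face of $K_1$ comes from $K$ or from $Q'$. So if $\ell$ faces are lost, then
\begin{equation}\label{loss}
|K_1|\le|K|+Cq-\ell/2.
\end{equation}

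We claim that after boundedly many folds, either $\ell\ge|\Sigma|$ or $K_1$ is locally injective at each point of the image of $E_0$. Keep folding at points of this image. If this goes on for long, then many blocks of $K^\circ$ come to meet the image. So we can stop at a bounded time and choose $|\Sigma|$ of them that are far apart, and far from $\Sigma$, in $K^\circ$.

From each chosen block, follow paths of blocks through $E_0$ to each face of $\Sigma$ and across it. Lift these paths to $K^\circ$ as far as possible, folding as we go. If one of the lifts is stopped by an exposed face, then that face is lost. If none is, then all faces of $\Sigma$ are lost. Either way we end with $\ell\ge|\Sigma|$, proving the claim.

If $|K_1|<|K|$, we take $K_*=K_1$. Otherwise, \eqref{loss} gives $\ell\le Cq$, which is less than $|\Sigma|$ when $\delta$ is small. So we may assume that $\ell\le Cq$ and that $K_1$ is locally injective along the image of $E_0$.

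\smallskip
\noindent\emph{Step 4: removing the bump.}
The cycle $z$ bounds a union of blocks of $E$. Let $P$ be the union of those lying in $E_0$. Every exposed face of $P$ comes from $\Sigma$ or from $Q'$.

Call a face of $\Sigma$ \emph{good} if it is not lost and its image in $K_1$ does not come from $Q'$. All but $Cq$ faces of $\Sigma$ are good. Each good face is an exposed face of $P$, and all but $Cq$ exposed faces of $P$ are good.

For a block $B$ of $P$, let $n(B)$ be the number of blocks of $P$ with the same image in $K_1$. If $B$ has a good face then $n(B)=1$. Indeed, there is no block beyond that face in $K_1$, so a second block would give a second exposed face of $P$ with the same image.

Apply Lemma \ref{cheeger} to $u=1-1/n$ on $P$. Suppose that a face of $K_1$ has $a$ unexposed preimages in $P$, and $e_\pm$ exposed ones with a block on the $\pm$ side. These contribute at most
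$$a\,\Big|\frac1{a+e_+}-\frac1{a+e_-}\Big|+e_++e_-\le2(e_++e_-)$$
to $\sum|\nabla u|$, omitting the first term if $a=0$. A good face contributes nothing. So at most $Cq$ blocks of $P$ have $n\ge2$.

Let $Q\subset P$ be the union of the blocks with $n\ge2$, the blocks with an exposed face that is not good, and the part of $P$ over $\partial M_0$. It has at most $Cq$ cells not mapping into the tubes. For any other block of $P$, all neighbors of its image in $K_1$ are images of its neighbors in $P$. So $P\setminus Q$ maps homeomorphically onto an open subset of $K_1$.

Let $\hat K_1$ be a completion with $b_1(\hat K_1)=\beta(K_1)$, and let $X$ be the complement of this open set in $\hat K_1$. Then $\hat K_1=X\cup_QP$. Let $Q''$ be given by Lemma \ref{hull} for $Q$. Then $X\cup_QQ''$ is a completion of a thick complex $K_*$, obtained from $K_1$ by deleting the blocks of $P$ not in $Q$ and adding the thick blocks of $Q''$. We have
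$$\hat K_1\cup_QQ''=(X\cup_QQ'')\cup_{Q''}(P\cup_QQ'').$$
Since $H_1(Q'')=0$, Mayer--Vietoris and Lemma \ref{glue} give
$$\beta(K_*)\le b_1(X\cup_QQ'')\le b_1(\hat K_1\cup_QQ'')\le\beta(K_1)\le\beta(K).$$

All but $Cq$ of the good faces have been deleted, and new exposed faces occur only on blocks of $Q$ and $Q''$. So
$$|K_*|\le|K|+Cq-|\Sigma|<|K|$$
if $\delta$ is small. The whole construction depends only on $K^\circ$ and involves boundedly many cells. Since $\delta$ is universal, $K_*$ is $c$-adjacent to $K$ for a universal $c$.
\end{proof}

\end{document}
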